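\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\tO}{\tilde O}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\plog}{\mathrm{polylog}}

\title{Exact Shortest Paths in Dynamic Streams in $n^{1/4+o(1)}$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a semi-streaming algorithm for exact single-source shortest paths in weighted directed graphs that uses $n^{1/4+o(1)}$ passes. The stream may contain both insertions and deletions. The best previous bound, even for reachability, was $n^{1/3+o(1)}$ passes [HLMT26]. More generally, for any $\beta\in[0,1]$ we use $\tO(n^{1+\beta})$ space and $n^{(1-\beta)^2/4+o(1)}$ passes.

The algorithm follows a schedule that devotes all of its memory to one small part of the graph at a time. Finding a schedule is itself a shortest path problem. We break this circularity with a chain of coarse approximations, similar to the one that [KLM+14] used for spectral sparsification. Within each part, distances to a few random pivots reduce the search to subgraphs with much smaller balls, and eventually to subgraphs that can be read by sparse recovery.
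\end{abstract}

\section{Introduction}

\subsection{The Multi-Pass Semi-Streaming Model}
A semi-streaming algorithm \cite{FKM} reads the edges of an $n$-vertex graph in sequence, using $\tO(n)=O(n\,\plog(n))$ bits of memory. In a \emph{dynamic} stream, edges may also be deleted. A single pass is then enough for many undirected problems, including connectivity \cite{AGM} and spectral sparsification \cite{KLM}.

Directed reachability and exact distances are harder. Reachability needs $\Omega(n^2)$ space in one pass \cite{HRR}. It needs $n^{2-o(1)}$ space in two passes \cite{AR}, and even in $o(\sqrt{\log n})$ passes \cite{CKP}. For these problems, the question is how many passes a semi-streaming algorithm must make.

\subsection{Streaming Shortest Paths}
Bellman--Ford uses $O(n)$ passes. Building on work of Fineman \cite{Fin}, Jambulapati, Liu, and Sidford gave a construction of shortcut edges that solves reachability in $n^{1/2+o(1)}$ passes \cite{JLS,AJJ}. Hoppenworth, Li, Mahabadi, and Tarnawski recently introduced implicit hopsets and obtained $n^{1/3+o(1)}$ passes for both reachability and shortest paths \cite{HLMT}. Guruswami and Onak proved a lower bound of $\Omega(\log n/\log\log n)$ passes \cite{GO}.

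The exponent $1/3$ is a natural obstacle. Even with unlimited preprocessing, the smallest hop bound known to be achievable with $\tO(n)$ extra edges is $\tO(n^{1/3})$, for reachability \cite{KP} as well as for approximate distances \cite{BW}. For exact distances, $O(n)$ extra edges cannot in general beat $\tilde\Omega(\sqrt n)$ hops \cite{BH}. This leaves open whether a semi-streaming algorithm can use $n^{1/3-\Omega(1)}$ passes for any of these problems.

\subsection{Our Contribution}
We show that it can for all of them.

\begin{theorem}[Main Result]\label{main}
Let $G$ be a simple directed graph on $n$ vertices with integer lengths in $[0,\poly(n)]$, given by a dynamic stream, and let $\beta\in[0,1]$. There is a polynomial time algorithm that, with high probability, computes exact distances and a shortest path tree from a given source using $\tO(n^{1+\beta})$ space and $n^{(1-\beta)^2/4+o(1)}$ passes. In particular, $\tO(n)$ space and $n^{1/4+o(1)}$ passes suffice.
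\end{theorem}

At the other end of the tradeoff, $\tO(n^{2-\eta})$ space allows $n^{\eta^2/4+o(1)}$ passes, so the exponent vanishes quadratically in $\eta$. We do not prove a matching lower bound.

Our construction has a parallel in the sparsifier of Kapralov, Lee, Musco, Musco, and Sidford \cite{KLM}. Their algorithm needs a coarse sparsifier to expose the important edges to sparse recovery. It obtains one from a chain of matrices, due to Miller and Peng \cite{MP}, that leads from a trivial matrix to the input by factors of two. Each solution is a coarse solution for the next link, where a new one is sampled from scratch, so the factors of two never accumulate. Our chain behaves similarly, with passes instead of accuracy. A schedule for one graph in our chain lets us search the next graph at twice the cost, and those searches are used only to sample a new schedule.

We borrow several tools. Distances through random pivots go back to \cite{UY}, and the sampling argument in Lemma~\ref{bands} is the one behind least-element lists \cite{Coh}. Our schedules use pivot partitions in the style of \cite{Fin,JLS}, with random radii as in \cite{CFR}. A related bootstrapping of shortcuts appears in \cite{HJSa}. Section~\ref{general} is a streaming implementation of known ideas: directed low-diameter decompositions \cite{BNW,ABC}, DAG covers and projections \cite{AHW,HJSb}, and the reduction from exact to approximate distances \cite{RHM}. The exponent $1/4$ comes from the recursion of Sections~\ref{recursive} and~\ref{pivots}.

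\subsection{Road Map}
\begin{description}
\item[Section \ref{prelim}] Fix notation and describe how the stream is accessed.
\item[Section \ref{overview}] Explain the algorithm and its exponent informally.
\item[Section \ref{recursive}] Build the chain of schedules and solve the acyclic case, assuming a search primitive.
\item[Section \ref{pivots}] Construct that primitive.
\item[Section \ref{general}] Handle cycles, with an $n^{o(1)}$ overhead in space.
\item[Section \ref{space}] Remove the overhead and prove Theorem~\ref{main}.
\end{description}

\section{Notation and Preliminaries}\label{prelim}

\subsection{Graph Notation}
Graphs are directed and have at most $n$ nodes, where $n$ is sufficiently large. Lengths $\ell(u,v)$ are integers in $[0,\poly(n)]$. We write $d(u,v)$ for distance and $|P|$ for the length of a path. A DAG always comes with a topological order. A \emph{colored subgraph} is obtained by deleting some nodes, coloring the rest, and keeping the monochromatic edges.

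Logarithms are binary and $(z)_+=\max\{z,0\}$. We fix $t=2^{\lceil\sqrt{\log n}\rceil}$, and we let $A=\Theta(\log^3n)$ be the factor in Lemma~\ref{bands}. The symbol $\Gamma$ stands for any quantity bounded by $2^{O(\sqrt{\log n}\log\log n)}$.

\subsection{Searches, Potentials, and Locality}
A \emph{search} with integer offsets $s(u)\in[0,\infty]$ and integer horizon $1\le R\le\poly(n)$ computes
\[
\delta(v)=\min\Big\{R,\ \min_u\,[s(u)+d(u,v)]\Big\}
\]
for every $v$. A backward search is a search in the reversed graph.

A \emph{potential} is a function $\pi$ with $\pi(v)\le\pi(u)+\ell(u,v)$ on every edge. Its \emph{reduced lengths} $\ell(u,v)+\pi(u)-\pi(v)$ are nonnegative. The function $\delta$ is a potential, and potentials are closed under minima, maxima, and adding constants.

The out-ball of $v$ of radius $R$ is $\{w:d(v,w)<R\}$, and the in-ball is defined symmetrically. A graph is \emph{$(D,R)$-local} if all in-balls and out-balls of radius $R$ have at most $D$ nodes. An \emph{$(N,D,q)$-instance} asks for at most $q$ searches, with a common horizon $R$, in one $(D,R)$-local DAG with at most $N$ nodes.

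\subsection{Relaxation and Sparse Recovery}
As in \cite{KLM}, every insertion and deletion specifies the length of its edge. Each graph we build has copies of vertices of $G$ as its nodes. A rule held in memory says which pairs of copies an edge of $G$ connects, and with what lengths. Further edges may be generated from a stored list. Thus a pass over $G$ gives a pass over any number of such graphs at once.

\begin{lemma}[Edge Access]\label{access}
In such a graph with $N$ nodes:
\begin{enumerate}
\item Suppose each edge has an $O(\log n)$-bit value that can be computed from the edge and the memory. The least value entering each node can be found in $O(\log n)$ passes and $\tO(N)$ space.
\item If the graph is $(D,R)$-local, its edges of length less than $R$ can be recovered in one pass and $\tO(ND)$ space.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, run a binary search at each node, using a counter for the entering edges below the current threshold. For the second, the short stream edges leaving $u$ form a $D$-sparse vector $x$ with entries $x_v=\ell(u,v)+1$. Maintain $\sum_v x_vv^i$ for $0\le i<2\lceil D\rceil$, modulo a prime larger than $n+R$. These sums determine $x$ by Reed--Solomon syndrome decoding. Both sketches are linear, so deletions cancel insertions.
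\end{proof}

A \emph{relaxation} replaces tentative distances $f(v)$ by $\min\{f(v),\min_u[f(u)+\ell(u,v)]\}$. It is an application of the first part.

\subsection{Failure Probabilities}
Every subroutine call uses fresh randomness. We analyze an ideal run in which each exact search returns the correct answer. Such an answer is determined by the input of the search, so it reveals nothing about the random choices used to compute it. The real run agrees with the ideal one until the first failure. There are $\poly(n)$ failure events, each of probability at most $n^{-c}$ for a constant $c$ of our choice, and we take a union bound. A run that exceeds its stated resources is stopped and counted as a failure.

\section{Algorithm Overview}\label{overview}
We first describe the acyclic case informally, ignoring $n^{o(1)}$ factors. Consider an $(N,D,q)$-instance with $b\ge q$ words of memory per node. If $D\le b$, sparse recovery solves it. Otherwise we want to make the balls smaller or the memory larger.

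\subsection{Pivots}
Sample pivots at rate $1/\Delta$ and suppose their distances to and from all nodes are known. Routing through pivots gives an upper bound on $\delta$. For each $v$, only about $\Delta$ nodes lie on routes to $v$ that beat this bound, since otherwise one of them would be a pivot. We turn this observation into a reduction from one search to $\plog(n)$ searches in graphs whose balls have size about $\Delta$.

\subsection{Sweeping in the Streaming Model}
A schedule splits the nodes into $L$ slots, so that short paths move forward through the slots and balls inside a slot have size $D/L$. We first compute pivot distances inside all slots \emph{simultaneously}, with $p$ pivots per ball. We then visit the slots \emph{one at a time}, which multiplies the memory per node by $L$. Each of the $q$ searches gets a share of this memory. The number of passes satisfies
\[
T(D,q,b)\ \lesssim\ T\Big(\frac DL,\,p,\,b\Big)+L\cdot T\Big(\frac{D}{Lp},\,1,\,\frac{bL}{q}\Big).
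\]
With $p=qL$, the guess $T=(Dq/b^2)^{1/4}$ makes each term on the right equal to the left. However, the pivot distances must fit in memory, so we need $p\le b$. We enforce this by varying $L$ and $p$ during the recursion.

\subsection{A Chain of Coarse Schedules}
Sampling a schedule requires searches in the graph being scheduled. Let $H_j$ keep only the edges inside consecutive blocks of $2^j$ nodes. A path of $H_j$ consists of at most two paths of $H_{j-1}$ and one more edge. So schedules for $H_{j-1}$ let us search $H_j$ at twice the usual cost. We use these searches to sample schedules for $H_j$, and then discard the old schedules.

\section{Recursive Schedule Construction}\label{recursive}
In this section we prove the acyclic case of our result.

\begin{theorem}[Acyclic Graphs]\label{dag}
A search in a DAG with at most $n$ nodes can be performed, with high probability, in $\tO(n^{1+\beta})$ space and $\Pi=n^{(1-\beta)^2/4+o(1)}$ passes.
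\end{theorem}

A \emph{schedule} gives each node a color and a numbered slot, with nodes of equal color in the same slot. A path \emph{respects} the schedule if each of its edges is monochromatic or leads to a strictly later slot.

\begin{lemma}[Schedule Sampling]\label{schedule}
Let $H$ be a $(D,R)$-local DAG with at most $N\le n$ nodes. Let $1\le L\le N$, $D\ge AL$, and $R'=\lceil R/t^3\rceil$. Using $\Gamma$ forward and backward searches with horizon $R$ in colored subgraphs of $H$, and $\tO(N)$ further space, we can sample a schedule such that:
\begin{enumerate}
\item There are at most $\Gamma L$ slots, each with at most $N/L$ nodes.
\item With high probability, the monochromatic edges form a $(2D/(AL),R')$-local graph.
\item Any fixed path of length less than $R'$ respects the schedule with probability at least $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with one color and run $k=\lceil\log_t(AL)\rceil\le\sqrt{\log n}+2$ stages. Before stage $i=0,\dots,k-1$, the current colored subgraph will be $(D_i,R_i)$-local, where $D_i=\lceil D/t^i\rceil$ and $R_i=R/2^i$. Distances in stage $i$ refer to that subgraph.

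In stage $i$, draw $\rho$ uniformly from $[R_i/2,R_i]$. Only $\lceil\rho\rceil$ matters. Draw $\Theta(t\log n)$ sets $Z$, each containing every node independently with probability $1/(2D_i)$. For each $Z$, two searches give every node $v$ the two bits
\[
[\,d(v,Z)\ge\rho\,]\qquad\text{and}\qquad[\,d(Z,v)<\rho\,].
\]
Refine the colors by these bits. The \emph{score} of $v$ in this stage is the number of its bits that equal one. We process the sets one at a time and rename the colors after each, which takes $\tO(N)$ space.

The slot of a node is its sequence of scores, in lexicographic order. This gives $O(t\log n)^k\le\Gamma L$ slots. Finally, cut each slot along the topological order into pieces of $\lfloor N/L\rfloor$ nodes and a remainder, and refine the colors accordingly. This adds at most $2L$ slots, and a path that respected the schedule still does. The first claim follows.

For the second claim, fix $v$ and consider its out-ball of radius $R_i/2$. Suppose a node $w$ of this ball is preceded, in topological order, by a set $B$ of at least $D_i/t$ nodes of the ball. A set $Z$ hits $B$ with probability at least $1/(4t)$. It misses the out-ball of $w$ of radius $R_i$ with probability at least $1/2$. These events are independent, because $w$ cannot reach $B$. If both occur, then $d(v,Z)<\rho\le d(w,Z)$. So with high probability $w$ and $v$ get different colors, and at most $\lceil D_i/t\rceil=D_{i+1}$ nodes of the ball keep the color of $v$. In-balls are symmetric. At the end $D_k\le 2D/(AL)$, and every integer below $R'$ is less than $R/t^3\le R_k$.

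For the third claim, say that an edge $(u,v)$ of the current subgraph \emph{fails} if some bit is one at $u$ and zero at $v$. For a given bit, the triangle inequality confines $\rho$ to an interval of length at most $\ell(u,v)$, an event of probability at most $2\ell(u,v)/R_i$. Since $2^k\le4t$, a path of length less than $R/t^3$ has a failing edge with probability $O(k\cdot t\log n\cdot 2^k/t^3)\le1/2$. Consider an edge that never fails but whose ends receive different colors in some stage. In the first such stage the score strictly increases along the edge, and all earlier scores agree. So the edge leads to a later slot.
\end{proof}

The next theorem, proved in Section~\ref{pivots}, says how schedules are used.

\begin{theorem}[Sweeping]\label{sweep}
Let $H$ be as in Lemma~\ref{schedule}, with $D=ALp\Delta$ for some $\Delta\ge1$ and $p\ge q\ge1$. Suppose we hold $\Theta(\log n)$ independent schedules from that lemma. Fix, independently of them, at most $q$ searches with horizon $R$ in a colored subgraph of $H$ or of its reverse. The procedure \texttt{Sweep} performs these searches with high probability using:
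\begin{enumerate}
\item $\Gamma$ many $(N,Ap\Delta,p)$-instances, solved one at a time.
\item $\Gamma L$ rounds. In a round, each search performs a relaxation or solves an $(N/L,A\Delta,1)$-instance, and the searches share their passes.
\end{enumerate}
It needs $\tO(Np)$ further space.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{dag}]
Let $M=\lceil(\log n)^{1/3}\rceil$, $\lambda=n^{1/M}$, and $B=\sqrt M$. The procedure below solves an $(N,Aq\lambda^m,q)$-instance $H$, where $m\ge0$ is an integer, $\lambda^m\le N\le n$, and $1\le q\le b$. The initial call is $\texttt{Search}(M,n,1,n^\beta)$.

\begin{framed}\noindent\textbf{Recursive Search}

\medskip\noindent$\texttt{Search}(m,N,q,b)$:
\begin{enumerate}
\item Let $\nu=\log_\lambda(b/q)$ and $\mu=m-\nu$. If $\mu\le0$, recover the edges of length less than $R$ by Lemma~\ref{access} and solve the instance in memory.
\item Otherwise set
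\[
\theta=\frac{\mu}{2m},\quad \xi=\frac12\Big(1-\frac\nu B\Big)_+,\quad x=\theta+\xi,\qquad
L=\lambda^x,\quad p=q\lambda^{1-x},\quad\Delta=\lambda^{m-1}.
\]
\item Number the nodes from $0$ in topological order. Let $H_j$ contain the edges $(u,v)$ with $\lfloor u/2^j\rfloor=\lfloor v/2^j\rfloor$. For $j=1,\dots,\lceil\log n\rceil$, sample $\Theta(\log n)$ schedules for $H_j$ by Lemma~\ref{schedule}. Answer each search it requests by a \texttt{Sweep} in $H_{j-1}$, a relaxation in $H_j$, and another \texttt{Sweep} in $H_{j-1}$, all restricted to the requested colored subgraph.
\item Answer the $q$ given searches by \texttt{Sweep}, using the last schedules.
\end{enumerate}
Solve the two kinds of instance created by \texttt{Sweep} using $\texttt{Search}(m-1,N,p,b)$ and $\texttt{Search}(m-1,N/L,1,bL/q)$, respectively.
\end{framed}

\paragraph{Correctness.}
In Step 2 we have $m\ge1$ and $0<x\le1$. Both $2\theta=1-\nu/m$ and $2\xi$ are at least $1-\nu$, so $x\ge1-\nu$. Hence $q\le p\le b$. Also $ALp\Delta=Aq\lambda^m$ and $N/L\ge\lambda^{m-1}$. Thus Theorem~\ref{sweep} applies and both recursive calls are legal. Step 3 answers its searches correctly because a path of $H_j$ has at most one edge outside $H_{j-1}$. The graph $H_0$ has no edges and needs no schedules, and the last graph of the chain is $H$.

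\paragraph{Space.}
In Step 1, balls have at most $Aq\lambda^m\le Ab$ nodes. So every call uses $\tO(Nb)$ space of its own. At any moment it has either one child with the same product $Nb$, or at most $q$ children with product $(N/L)(bL/q)=Nb/q$. Each of the $M+1$ levels therefore uses $\tO(n^{1+\beta})$ space in total.

\paragraph{Passes.}
Give the first kind of child the type $y=0$ and the second the type $y=1$. A call makes at most $\Gamma\max_y\lambda^{xy}T_y$ passes, where $T_y$ bounds the passes of a child of type $y$. So the total is at most $\Gamma^M\lambda^{S}$, where $S$ is the largest value of $\sum xy$ along a branch of the recursion. A child of type $y$ has
\[
m'=m-1,\qquad \mu'=\mu-x-y,\qquad \nu'=\nu+x+y-1.
\]
For a call that is not a leaf, define
\[
\Phi=\frac{\mu^2}{4m}+\psi(\nu),\qquad\psi(\nu)=\frac B4\Big(1-\frac\nu B\Big)_+^2 .
\]
Consider a step between two such calls. Since $|\mu'-2\theta m'|=|2\theta-x-y|\le2$,
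\[
\frac{\mu'^2}{4m'}=\theta\mu'-\theta^2m'+\frac{(\mu'-2\theta m')^2}{4m'}
\le\frac{\mu^2}{4m}-\theta(x+y)+\theta^2+\frac1{m'}.
\]
We have $\psi'(\nu)=-\xi$, the function $\psi'$ is $\frac1{2B}$-Lipschitz, and $|\nu'-\nu|\le1$. Therefore
\[
\psi(\nu')\le\psi(\nu)-\xi(x+y-1)+\frac1{4B}.
\]
Adding these bounds, and using $x-\theta=\xi$ and $1-2\theta=\nu/m$, gives
\[
xy+\Phi'-\Phi\ \le\ \xi\Big(\frac\nu m-\xi\Big)+\frac1{m'}+\frac1{4B}.
\]
The first term on the right is at most $(\nu/m)^2/4$, and it vanishes unless $\nu<B$. So it is at most $\min\{1,B/m\}^2/4$. Over all $m\le M$, the right side sums to $O(B+\log M+M/B)=O(\sqrt M)$. The last step of a branch has $xy\le1$. Since $\Phi\ge0$ always, and $\Phi\le(1-\beta)^2M/4+B/4$ initially,
\[
S\le(1-\beta)^2M/4+O(\sqrt M).
\]
Finally, $\Gamma^M$ and $\lambda^{O(\sqrt M)}$ are both $2^{O((\log n)^{5/6}\log\log n)}=n^{o(1)}$.
\end{proof}

\section{Streaming Search from Pivots}\label{pivots}
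We first show how to search a single slot. Fix a DAG $W$ and a search in it, with offsets $s$, horizon $R$, and answer $\delta$. Let $Z_0,\dots,Z_{2h}$, with $h=\Theta(\log n)$, be independent samples of the nodes at rate $1/\Delta$. Their members are the \emph{pivots}. The \emph{labels} are the values $\min\{R,d(v,z)\}$ and $\min\{R,d(z,v)\}$ for all nodes $v$ and pivots $z$.

For two potentials $\lo$ and $\hi$, say that $v$ \emph{sees} $w$ in $(\lo,\hi)$ if
\[
\lo(v)+d(v,w)<\hi(w).
\]
Raising $\lo$ or lowering $\hi$ can only shrink this relation.

\begin{lemma}[Thin Bands]\label{bands}
From $s$ and the labels we can compute integer potentials $0\le\pi_0\le\dots\le\pi_k\le R$, with $k=O(\log^2n)$, such that with high probability:
\begin{enumerate}
\item $\pi_0\le\delta\le\pi_k$.
\item In each band $(\pi_i,\pi_{i+1})$, every node sees at most $A\Delta$ nodes and is seen by at most $A\Delta$ nodes.
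\end{enumerate}
\end{lemma}
\begin{proof}
We use one fact three times: if a fixed list is sampled at rate $r$, then with high probability only $O(r^{-1}\log n)$ entries precede every sampled entry. In the definitions below, replacing $d$ by $\min\{R,d\}$ changes nothing, so the labels suffice.

\emph{The top potential.} The labels and $s$ determine $\delta(z)$ for each pivot $z$. Let
\[
\hi_0(w)=\min\Big\{R,\ \min_{z\in Z_0}[\delta(z)+d(z,w)]\Big\}\ \ge\ \delta(w).
\]
Fix $w$ and list the nodes $v$ by increasing $\delta(v)+d(v,w)$. Any node that sees $w$ in $(\delta,\hi_0)$ precedes all of $Z_0$. So there are at most $K_1=\Theta(\Delta\log n)$ such nodes.

\emph{Peeling from above.} For $i=1,\dots,h$, thin $Z_i$ to a sample $Z$ of rate $1/(2K_1)$, and set
\[
\hi_i(v)=\max\Big\{0,\ \max_{z\in Z}[\hi_{i-1}(z)-d(v,z)]\Big\}.
\]
This is a potential, and $\hi_i\le\hi_{i-1}$. Fix $v$ and list the nodes $w$ by decreasing $\hi_{i-1}(w)-d(v,w)$. The sampling fact shows that $v$ sees at most $K_2=\Theta(K_1\log n)$ nodes in $(\hi_i,\hi_{i-1})$.

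Let $\Psi_i=\sum_v(\hi_i(v)-\delta(v))_+$. If $\hi_i(v)>\delta(v)$, then the maximum defining $\hi_i(v)$ is attained by some $z\in Z$ that $v$ sees in $(\delta,\hi_{i-1})$. Since $\delta(z)\le\delta(v)+d(v,z)$,
\[
\hi_i(v)-\delta(v)\le\hi_{i-1}(z)-\delta(z).
\]
Each $z$ is seen by at most $K_1$ nodes, so $\Psi_i\le K_1\sum_{z\in Z}(\hi_{i-1}(z)-\delta(z))_+$. Given the earlier samples, this has expectation $\Psi_{i-1}/2$. As $\Psi_0\le nR$ and $\Psi_h$ is an integer, $\Psi_h=0$ with high probability. That is, $\hi_h\le\delta$.

\emph{Peeling from below.} Let $(\lo_0,\hi)$ be any of the $h$ bands just built. For $i=1,\dots,h$, thin $Z_{h+i}$ to a sample $Z$ of rate $1/(2K_2)$, and set
\[
\lo_i(w)=\min\Big\{\hi(w),\ \min_{z\in Z}[\lo_{i-1}(z)+d(z,w)]\Big\}.
\]
This is a potential between $\lo_{i-1}$ and $\hi$. In $(\lo_{i-1},\lo_i)$, each node still sees at most $K_2$ nodes, and the sampling fact shows that it is seen by $O(K_2\log n)$. We choose $A$ so that both bounds are at most $A\Delta$.

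If $\lo_i(w)<\hi(w)$, then the minimizing $z\in Z$ sees $w$ in $(\lo_{i-1},\hi)$, and $\hi(w)-\lo_i(w)\le\hi(z)-\lo_{i-1}(z)$. Each $z$ sees at most $K_2$ nodes, so $\sum_w(\hi(w)-\lo_i(w))$ at least halves in expectation. Thus $\lo_h=\hi$ with high probability. Listing all of these potentials in increasing order proves the lemma.
\end{proof}

\begin{lemma}[Searching a Slot]\label{slot}
Suppose $W$ has at most $N'$ nodes. Given the labels, $\delta$ can be computed with high probability using $O(\log^3n)$ relaxations and $(N',A\Delta,1)$-instances.
\end{lemma}
\begin{proof}
Maintain $f\ge\delta$, starting from $f=\min\{s,\pi_k\}$. Call $f$ \emph{correct below} a potential $\tau$ if $f(v)=\delta(v)$ whenever $\delta(v)<\tau(v)$. It is trivially correct below $\p_0$. Once it is correct below $\pi_k$, it equals $\delta$, because $\delta\le f\le\pi_k$.

To cross a band $(\lo,\hi)$, let $\tau_a=\min\{\hi,\lo+a-1\}$ for $a=1,2,4,\dots$. Then $\tau_1=\lo$, and $\tau_a=\hi$ once $a>R$. Suppose $f$ is correct below $\tau_a$. Relax once and let
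\[
X=\{v:\ \hi(v)-\lo(v)\ge a,\ \ f(v)\ge\tau_a(v)\}.
\]
On $X$ we have $\tau_a=\lo+a-1$. Search $W[X]$ with lengths reduced by $\lo$, offsets $f-\tau_a$, and horizon $a$. Wherever the result $\delta'(v)$ is less than $a$, set $f(v)\leftarrow\min\{f(v),\tau_a(v)+\delta'(v)\}$. Each new value has the form $f(u)+|P|$ for a path $P$ from $u$ to $v$, so $f\ge\delta$ still holds.

This search is an $(N',A\Delta,1)$-instance. Indeed, if the reduced distance from $v$ to $w$ is less than $a$, then $\lo(v)+d(v,w)<\lo(w)+a\le\hi(w)$, so $v$ sees $w$.

Now let $\tau_a(v)\le\delta(v)<\tau_{2a}(v)$, and take a path attaining $\delta(v)$. Since $\tau_{2a}$ is a potential, every node on the path has $\delta<\tau_{2a}$. Consider the longest suffix on which $\delta\ge\tau_a$. Its nodes satisfy $\tau_a\le\delta<\hi$, so they lie in $X$. Its first node has $f=\delta$ after the relaxation, because it is the start of the path or follows a node with $\delta<\tau_a$. Hence $\delta'(v)=\delta(v)-\tau_a(v)<a$, and $f$ becomes correct below $\tau_{2a}$.
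\end{proof}

\begin{proof}[Proof of Theorem \ref{sweep}]
Let $F$ be the given colored subgraph. For backward searches, reverse the order of the slots. Each search keeps its own tentative distances, initially $f=\min\{s,R\}$.

\begin{framed}\noindent\textbf{Scheduled Search}

\medskip\noindent\texttt{Sweep}: for $r=0,R',2R',\dots$ with $r<R$, and for each schedule:
\begin{enumerate}
\item Let $F'$ consist of the edges of $F$ that are monochromatic in the schedule. Sample fresh pivots and compute their labels in $F'$, with horizon $R'$.
\item For each slot in order, do the following for all searches in parallel:
\begin{enumerate}
\item Relax $f$ in $F$.
\item Use Lemma~\ref{slot} to search the part of $F'$ in this slot with horizon $R'$. The offset of $v$ is $f(v)-r$ if $f(v)\ge r$, and $\infty$ otherwise.
\item Wherever the result $\delta'(v)$ is less than $R'$, set $f(v)\leftarrow\min\{f(v),r+\delta'(v)\}$.
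\end{enumerate}
\end{enumerate}
\end{framed}

\paragraph{Implementation.}
The graph $F'$ is $(2p\Delta,R')$-local, so with high probability each ball contains at most $\kappa=\Theta(p\log n)$ pivots. Draw $\Theta(\kappa\log n)$ test sets, each containing every pivot independently with probability $1/(2\kappa)$. Search forward and backward from each test set. This takes $O(\log^2n)$ many $(N,Ap\Delta,p)$-instances, and the results occupy $\tO(Np)$ space.

Fix a pivot $z$ and a node $v$. The forward search from a test set containing $z$ gives $v$ a value of at most $\min\{R',d(z,v)\}$. Equality holds if the set contains no other pivot from the in-ball of $v$. A test set contains $z$ and no such other pivot with probability at least $1/(4\kappa)$. So, with high probability, the label is the maximum value over the test sets containing $z$. The other direction is symmetric.

There are at most $t^3$ values of $r$ and at most $\Gamma L$ slots. The bounds in the theorem follow from Lemma~\ref{slot}.

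\paragraph{Correctness.}
In the ideal run, the offsets in Step 2(b) do not depend on the pivots, so Lemma~\ref{slot} applies. We always have $\delta\le f\le R$. Assume that $f$ is correct wherever $\delta<r$, and let $r\le\delta(v)<\min\{R,r+R'\}$. Fix a path attaining $\delta(v)$. Its suffix of nodes with $\delta\ge r$ has length less than $R'$, so with high probability it respects one of the schedules.

The first node of this suffix is correct after the first relaxation. Under that schedule, the suffix consists of monochromatic subpaths in strictly increasing slots. Step 2(b) carries correct values along each subpath, and Step 2(a) carries them into the next one. So $f(v)$ becomes correct, and induction on $r$ completes the proof.
\end{proof}

\section{Shortest Paths in General Digraphs}\label{general}
An \emph{ordering} is an ordered partition of a set of nodes into blocks. An edge is \emph{backward} if it leads to an earlier block. A graph is \emph{$k$-blocked} if it comes with an ordering that has no backward edges and has at most $k$ nodes per block. Theorem~\ref{dag} handles $k=1$, and we will increase $k$ by factors of $t$.

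An \emph{approximate search} is given lengths in $[1,n^2]$ and offsets in $[0,n^2]\cup\{\infty\}$. For each $v$, it returns an overestimate of $\min_u[s(u)+d(u,v)]$ that is within a factor $1+1/\log^2n$. We need streaming versions of two known tools, which we prove in the appendices.

\begin{lemma}[Low-Diameter Ordering, after \cite{BNW,ABC}]\label{ldd}
For a graph $H$ and $\rho>0$, we can sample an ordering in which, with high probability, $d(u,v)\le\rho$ for all $u,v$ in a common block. Each edge $e$ is backward with probability $O(\ell(e)\log^2n/\rho)+n^{-c}$. This takes $\tO(n)$ space and $O(\log^2n)$ forward and backward searches, with horizon $\lfloor\rho\rfloor+1$, in colored subgraphs of $H$.
\end{lemma}

\begin{lemma}[Exact from Approximate, after \cite{RHM}]\label{boost}
A search in $H$ reduces to $O(\log^2n)$ approximate searches in subgraphs of $H$ with modified lengths, using $\tO(n)$ further space and $\plog(n)$ further passes.
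\end{lemma}

\subsection{A Chain of Coarse Orderings}
Lemma~\ref{ldd} needs searches in the graph that we are trying to search. A second chain resolves this. Its links are the \emph{scales} $a=\frac12,1,2,4,\dots$, up to the first power of two above $n^3$.

\begin{lemma}\label{chain}
Let $H$ have lengths in $[1,n^2]$, and let $k\ge1$, $0<\epsilon\le1/2$, and $K=\Theta(\epsilon^{-1}\log^4n)$. For every scale $a$, we can compute a node set $V_a$ and $O(\log n)$ orderings of $V_a$ such that, with high probability:
\begin{enumerate}
\item Each $v\notin V_a$ has a \emph{center} $c(v)$ within distance $\epsilon a$ in both directions. Any union of strongly connected components with $m$ nodes contains $O((m/k)\log^2n)$ centers.
\item All blocks have at most $k$ nodes.
\item Any fixed path of length at most $a$ either contains a node outside $V_a$, or has at most $K$ backward edges in one of the orderings.
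\end{enumerate}
This takes $\tO(n)$ space, $\tO(K)$ relaxations, and $\tO(K)$ searches in $k$-blocked subgraphs of $H$ or its reverse.
\end{lemma}
\begin{proof}
Define an \emph{$a$-scan} of a subgraph of $H[V_a]$ as follows. For each ordering of scale $a$, alternate $K+1$ times between a search along the edges that are not backward and a relaxation. A scan propagates tentative distances along every path that has at most $K$ backward edges in some ordering.

Let $V_{1/2}$ contain all nodes, ordered into singletons. To pass from scale $a/2$ to $a$, proceed in two phases.
\begin{itemize}
\item Apply Lemma~\ref{ldd} to $H[V_{a/2}]$ with $\rho=\epsilon a$, independently $\Theta(\log n)$ times. In each block with more than $k/2$ nodes, choose a center. Remove all of these blocks from $V_{a/2}$ to obtain $V_a$.
\item Apply the lemma to $H[V_a]$ with $\rho'=\epsilon a/(c_0\log^2n)$, for a large constant $c_0$, independently $\Theta(\log n)$ times. These are the orderings of scale $a$.
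\end{itemize}
All requested searches concern paths of length at most $a/2$ in $H[V_{a/2}]$. In the ideal run, these searches are independent of the orderings of scale $a/2$, given $V_{a/2}$. So $(a/2)$-scans answer them correctly.

The first claim holds because there are $O(\log^2n)$ first-phase orderings in all, each with disjoint blocks. The third follows from Markov's inequality and the independent repetitions.

For the second, suppose $v$ has more than $k$ nodes within distance $\rho'$, in both directions, in $H[V_{a/2}]$. A first-phase ordering separates one of them from $v$ only if a fixed closed walk of length at most $2\rho'$ has a backward edge. This has probability at most $1/4$. So with probability at least $1/2$, the block of $v$ keeps at least half of these nodes and is removed. With high probability, no such $v$ survives in $V_a$. A second-phase block with more than $k$ nodes would contain one.
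\end{proof}

\subsection{Unrolling into a DAG}
An \emph{unrolling} of $H$ consists of a word whose letters are nodes of $H$, and a set of shortcut edges $(u,v)$ of length at least $d(u,v)$. A walk along edges and shortcuts is \emph{covered} if its nodes form a subsequence of the word. The unrolling has \emph{stretch} $\alpha$ if every pair $u,v$ at finite distance has a covered walk of length at most $\alpha d(u,v)$. Searching along covered walks is a search in a DAG whose nodes are the positions of the word.

\begin{lemma}\label{small}
There is a $g=n^{o(1)}$ such that a search in any graph with at most $n/g$ nodes takes $\tO(n^{1+\beta})$ space and $n^{o(1)}\Pi$ passes, with high probability.
\end{lemma}
\begin{proof}
Let $\epsilon=1/\log^4n$. By induction on $j\le\lceil\sqrt{\log n}\rceil$, we give two procedures for $t^j$-blocked graphs. The first unrolls a graph with lengths in $[1,n^2]$, with stretch $\alpha_j=(1+4\epsilon)^{O(j\log n)}$. The second performs an exact search. Since $\alpha_j\le1+1/\log^2n$, the second follows from the first by Theorem~\ref{dag} and Lemma~\ref{boost}.

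For $j=0$, the topological order is an unrolling of stretch $1$. For $j\ge1$, let $H^\circ$ consist of the edges inside the given blocks. It suffices to unroll $H^\circ$. We can then restrict the word to each block and concatenate the results in block order, since every path of $H$ visits the blocks in that order.

Apply Lemma~\ref{chain} to $H^\circ$ with $k=t^{j-1}$, using the exact search procedure for $j-1$. Each given block contains $O(t\log^2n)$ centers. Start with a word that lists every node once. For each scale $a\ge1$ in turn, do the following.
\begin{enumerate}
\item Search to and from every center, along the walks covered by four consecutive copies of the current word. Store the resulting distances as shortcuts, and append three lists of all nodes to the word. One DAG search handles a center from every given block at once.
\item For each ordering of scale $a$, delete its backward edges from $H^\circ[V_a]$ and unroll the resulting $t^{j-1}$-blocked graph. Keep its shortcuts and append $K+1$ copies of its word.
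\end{enumerate}

Suppose that before scale $a$, pairs at distance at most $a/2$ have stretch at most $\alpha$, where $\alpha\ge\alpha_{j-1}$. A path of length at most $2a$ splits into at most four subpaths of length at most $a/2$, joined by single edges. So the new shortcuts are within a factor $\alpha$ for distances up to $2a$.

Now take a shortest path $P$ from $u$ to $v$ with $a/2<|P|\le a$. If it contains some $w\notin V_a$, then $u,c(w),v$ is a covered walk of length at most $\alpha(|P|+2\epsilon a)\le\alpha(1+4\epsilon)|P|$. Otherwise some ordering splits $P$ into at most $K+1$ subpaths without backward edges, and Step 2 gives a covered walk of length at most $\alpha_{j-1}|P|$. Each of the $O(\log n)$ scales thus costs a factor $1+4\epsilon$, as required.

With each increase in $j$, the word grows by a factor $\plog(n)$. The number of shortcuts per node is at most $t(\log n)^{O(j)}$. Hence, for some $g=t(\log n)^{O(\sqrt{\log n})}$, every DAG we search has at most $n$ nodes and every unrolling has at most $n$ shortcuts. The recursion has depth $O(\sqrt{\log n})$, so the space bound follows.

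Let $U_j$ and $E_j$ count the passes of the two procedures. Then
\[
U_j\le\plog(n)\,(E_{j-1}+U_{j-1}+t\Pi),\qquad E_j\le\plog(n)\,(U_j+\Pi).
\]
Thus $E_j\le t(\log n)^{O(j+1)}\Pi=n^{o(1)}\Pi$. For the largest $j$, every graph is $t^j$-blocked with a single block.
\end{proof}

\section{Removing the Space Overhead}\label{space}
Lemma~\ref{small} applies only to graphs with $n/g$ nodes. We close the gap with one more use of Lemma~\ref{chain}, this time spending a factor $\poly(g)$ in passes instead of storing an unrolling.

\begin{proof}[Proof of Theorem \ref{main}]
First consider an $(n/g)$-blocked graph on $n$ nodes. Merge consecutive blocks into $O(g)$ groups of at most $n/g$ nodes. Visit the groups in order, relaxing and then applying Lemma~\ref{small} to each. This performs a search in $n^{o(1)}\Pi$ passes.

By Lemma~\ref{boost}, it remains to perform an approximate search in an arbitrary graph $H$ on $n$ nodes. Apply Lemma~\ref{chain} with $k=n/g$. It creates at most $C=O(g\log^2n)$ centers, and we choose $\epsilon=1/(4C\log^2n)$. For each scale $a$, temporarily join every $v\notin V_a$ to $c(v)$, in both directions, by edges of length $\lfloor\epsilon a\rfloor$. These edges do not shorten any distance. Alternate $O(C)$ times between an $a$-scan and a relaxation that includes the new edges.

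Fix a shortest path $P$ with $a/2<|P|\le a$ and walk along it. On meeting a node $w\notin V_a$, jump through $c(w)$ to the last node of $P$ outside $V_a$ with the same center, and continue along the next edge of $P$. There are at most $C$ jumps. Apart from $O(C)$ single edges, the resulting walk consists of at most $C+1$ subpaths of $P$ inside $V_a$. With high probability, one scan traverses any of these subpaths. So the algorithm finds a walk of length at most $|P|+2C\epsilon a\le(1+1/\log^2n)|P|$.

Since $C$ and $K$ are $n^{o(1)}$, we use $n^{o(1)}\Pi$ passes and $\tO(n^{1+\beta})$ space in total. Every step takes polynomial time. To obtain a shortest path tree, run the algorithm with the positive lengths $(n+1)\ell+1$. Then use Lemma~\ref{access} to select, for each reachable vertex other than the source, an entering edge on which the triangle inequality is tight.
\end{proof}

\appendix

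\section{Low-Diameter Orderings}
\begin{proof}[Proof of Lemma \ref{ldd}]
Maintain an ordered partition, initially with one part. Singletons are final blocks. Let $r=\rho/8$, and consider a part $X$ that is not final. In this proof, balls are closed and are taken in $H[X]$.

Search to and from $\Theta(\log n)$ random nodes of $X$. With high probability, this estimates the size of every ball of radius $r$ with error less than $0.1|X|$. Call a node \emph{out-light} if its out-ball estimate is at most $0.6|X|$, and define \emph{in-light} in the same way. Call a node \emph{heavy} if it is neither. One of the three classes has at least $|X|/3$ nodes.

Suppose it is the out-light class. Give each out-light node an independent exponential radius with mean $r/\Theta(\log n)$. With high probability, all radii are at most $r$. List these nodes in a fixed order. By binary search, find the shortest prefix whose out-balls have a union $Y$ of size at least $0.1|X|$. Each union takes one search, with the radii encoded in the offsets. Then $|Y|\le0.8|X|$, and we replace $X$ by $(X\setminus Y,\,Y)$. An edge $(u,v)$ becomes backward only if the first ball containing $u$ misses $v$. By memorylessness, this has probability $O(\ell(u,v)\log n/r)$. The in-light case is symmetric.

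Otherwise choose a heavy node $z$. Both balls of a heavy node contain more than half of $X$, so every heavy node is within $2r$ of $z$ in both directions. Let $Y^+$ and $Y^-$ be the out-ball and in-ball of $z$ for a radius uniform in $[2r,4r]$. Replace $X$ by
\[
(X\setminus Y^+,\quad Y^+\cap Y^-,\quad Y^+\setminus Y^-).
\]
The middle part has pairwise distances at most $\rho$ in $H$ and contains all heavy nodes. Declare it final. An edge $e$ becomes backward only if it leaves $Y^+$ or enters $Y^-$, which has probability at most $\ell(e)/r$.

In every case, the new parts that are not final have at most $0.9|X|$ nodes. So there are $O(\log n)$ rounds. Using the parts as colors, each round handles all of them with $O(\log n)$ searches. Summing the probabilities over the rounds proves the lemma.
\end{proof}

\section{Exact Distances from Approximate Distances}
\begin{proof}[Proof of Lemma \ref{boost}]
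Add a source $o$ with an edge of length $\min\{s(v),R\}$ to each $v$, and let $V$ be the enlarged node set. Replace each length $\ell$ by $(n+1)\ell+1$, so that $\delta(v)=\lfloor d(o,v)/(n+1)\rfloor$.

Suppose all current lengths are at least $\eta>0$ and all distances from $o$ are at most $Q$. We will find $\phi\ge0$ such that
\begin{itemize}
\item $\phi(o)=0$, and $\phi(v)-\phi(u)\le\ell(u,v)/2$ on every edge;
\item $\phi(v)\ge Q/64$ whenever $d(o,v)\ge Q/2$.
\end{itemize}
Reducing the lengths by $\phi$ replaces $(\eta,Q)$ by $(\eta/2,63Q/64)$. After $O(\log n)$ repetitions $Q<1$, and the sum of the potentials, rounded up, gives the exact distances. The intermediate lengths are dyadic rationals with $O(\log n)$ bits.

Let $\zeta=8/\log^2n$ and $\gamma_i=Q((1-\zeta)/2)^i$. We build nested sets $X_\sigma$ for dyadic $\sigma\in[0,1]$, starting from $X_0=\{o\}$ and $X_1=V$. For consecutive multiples $\sigma<\sigma'$ of $2^{-i}$, we maintain
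\begin{equation}\label{gap}
d(X_\sigma,\,V\setminus X_{\sigma'})\ge\gamma_i.
\end{equation}
To refine level $i$, color the nodes by the shells $X_{\sigma'}\setminus X_\sigma$. The offset of a node in such a shell is the least length of an edge entering it from $X_\sigma$, which Lemma~\ref{access} provides. Discard lengths and offsets that are at least $\gamma_i$, and round the others up to multiples of $\zeta\gamma_i/(8n)$. In these units they lie in $[1,n^2]$.

One approximate search in the colored graph now gives values $e(v)\ge d(X_\sigma,v)$. If $d(X_\sigma,v)<\gamma_i$, then by \eqref{gap} a shortest path stays in the shell after its first node, and so $e(v)\le d(X_\sigma,v)+\zeta\gamma_i/2$. Define the midpoint set by adding to $X_\sigma$ the shell nodes with $e(v)<\gamma_i/2$. This set contains all nodes at distance less than $\gamma_{i+1}$ from $X_\sigma$, and only nodes at distance less than $\gamma_i/2$. Hence \eqref{gap} holds for both halves.

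Stop at level $k=\lceil\log(2Q/\eta)\rceil=O(\log n)$. For $i\le k$ we have $\gamma_i\ge Q2^{-i}/2$. Let $\sigma(v)$ be the least index of a set containing $v$. Consider an edge $(u,v)$ with $J=\sigma(v)-\sigma(u)>0$. If $J=2^{-k}$, then $\ell(u,v)\ge\eta\ge QJ$. Otherwise the interval $[\sigma(u),\sigma(v)-2^{-k}]$ has length at least $J/2$, and it contains a dyadic interval of length $2^{-i}\ge J/8$ with $i\le k$. Then \eqref{gap} gives $\ell(u,v)\ge QJ/16$.

So $\phi=Q\sigma/32$ has the first property. It has the second because a node with $d(o,v)\ge Q/2$ lies outside $X_{1/2}$.
\end{proof}

\end{document}
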